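\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Frustration-Free Hamiltonians for All Free Fermion Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that every phase in the periodic table of topological insulators and superconductors, in every dimension $d\geq2$ and every symmetry class, contains a gapped frustration-free Hamiltonian of finite range with finite dimensional sites. The Hamiltonians are sums of symmetric local projectors and have a unique, uniformly gapped ground state on large dyadic tori. They are interacting and are not translation invariant. Thus the obstruction found by Read for periodic quadratic Hamiltonians is not a property of the phases themselves. The proof combines a hierarchical local implementation of quasi-local constraints with a meromorphic map of degree one and finite order from the $d$-torus to the $d$-sphere.
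\end{abstract}

\tableofcontents

\section{Introduction}

The ground state $\Psi$ of a \textit{frustration-free} lattice Hamiltonian is determined by the equations
\begin{equation}\label{FF}
\Pi_i\Psi=0\quad\text{for all }i,\qquad H=\sum_i\Pi_i,
\end{equation}
where the $\Pi_i$ are projectors of bounded range acting on sites of bounded dimension. Most solvable models of topological phases, such as those of [Levin and Wen 2005], have this form. It is a basic problem to decide which gapped phases contain a system \eqref{FF}.

The standard candidates for exceptions are the free fermion phases classified in [Kitaev 2009] and [Ryu et al.\ 2010]. For periodic quadratic Hamiltonians, \eqref{FF} forces the Chern number to vanish; see [Chen et al.\ 2014] and [Dubail and Read 2015]. By [Read 2017], the same holds for the strong invariants of all ten symmetry classes in all dimensions $d\geq2$. For interacting systems, commuting projectors exclude a Hall conductance [Kapustin and Fidkowski 2020], and \eqref{FF} excludes the finite size gap expected of a chiral edge [Lemm and Mozgunov 2019]. It is conjectured in [Sengoku, Po, and Watanabe 2025] and, for the Hall conductance, in [Bachmann, Du, and Fraas 2026] that no chiral phase contains a gapped system \eqref{FF}.

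In the positive direction, commuting projector models are known for some non-chiral entries of the table; see [Wang, Ning, and Chen 2018], [Metlitski 2019], and [Son and Alicea 2019]. More general constructions give up either the finite range, as in [Hastings 2006], [Kitaev 2006], and [Sengoku, Po, and Watanabe 2025], or the finite dimension of the sites, as in [DeMarco and Wen 2021] and [Jones, Sopenko, and Thorngren 2026].

In this paper we keep both requirements and realize the whole table by one construction. The ground state of a free system is annihilated by linear field operators with infinite tails. We truncate these operators and let ancillas evaluate the omitted tails exactly, scale by scale. The evaluation at distance $r$ takes only slightly more than $r$ local steps. It is therefore compatible with a gap when the tails decay like $\exp(-r^{1+\eta})$, and we prove that every phase has a representative with such tails.

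\head{Organization of the paper.} The general theory occupies \S\ref{rewriting}--\S\ref{gap}. In \S\ref{rewriting} we express the vacuum conditions by rewriting rules on a hierarchy of registers. These rules are turned into local constraints in \S\ref{local}. In \S\ref{dressing} we connect their solution to the free state by a quasi-local unitary, which is used in \S\ref{gap} to prove the gap. The applications to the periodic table and to infinite systems are in \S\ref{applications}. The remainder of this introduction fixes the setting and states the results.

\head{Notations for free fermions.} Let $\mathcal V$ be an even dimensional Hilbert space with a conjugation $v\mapsto\bar v$ and an orthonormal basis $(v_i)$. A compact group $G$ acts on $\mathcal V$ by unitary or antiunitary maps commuting with the conjugation. The fields $c(\varphi)$ are linear in $\varphi\in\ell^2(\mathbb Z^d,\mathcal V)$ and satisfy
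\[
c(\varphi)^*=c(\bar\varphi),\qquad\{c(\varphi),c(\varphi')\}=\langle\bar\varphi,\varphi'\rangle .
\]
We write $c_x(v)=c(\delta_xv)$. A \textit{band projection} is a translation invariant orthogonal projection $P$ with smooth symbol that commutes with $G$ and satisfies $\bar P=1-P$. Its vacuum $\psi$ is defined by $\langle\psi|c(\varphi)=0$ for $\varphi\in\operatorname{Ran}P$. All ten symmetry classes arise in this way; see [Kennedy and Zirnbauer 2016]. We work on the tori $(\mathbb Z/2^n\mathbb Z)^d$, with periodized kernels and the maximum norm $|\cdot|$. All tensor products are graded.

\head{Phases.} Two families of states on these tori are \textit{in the same phase} if, after adjoining $G$-invariant product states, they are related by a unitary evolution of bounded duration whose anti-Hermitian generator $\sum_YK_Y(t)$ has even $G$-invariant terms and satisfies
\begin{equation}\label{LGA}
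\sup_{n,t,x}\ \sum_{Y\ni x}(1+\operatorname{diam}Y)^k\|K_Y(t)\|<\infty\quad\text{for every }k.
\end{equation}

\begin{definition}
A band projection $P$ is \textit{rapid} if there are a positive even scalar function $N(k)$ and $\eta\in(0,1]$ such that the kernel of $F:=NP$ satisfies $\|F(z)\|\leq C\exp(-c|z|^{1+\eta})$.
\end{definition}

Since $N$ is a multiple of $\operatorname{Tr}F$, the kernels of $1/N$ and $P$ then decay exponentially.

\begin{theorem}\label{main}
Let $d\geq2$ and let $P$ be rapid. For all large $n$ one can add ancillas to the torus and find even $G$-invariant projectors $\Pi_i$ such that the following hold, with constants independent of $n$:
\begin{enumerate}
\item[\bf(i)] The dimension of the sites, the range of the $\Pi_i$, and the number of $\Pi_i$ acting on a site are bounded.
\item[\bf(ii)] The kernel of $H=\sum_i\Pi_i$ is spanned by one vector $\Psi\neq0$.
\item[\bf(iii)] $H\geq\gamma>0$ on $\Psi^\perp$.
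\item[\bf(iv)] $\Psi$ is in the same phase as the vacuum of $P$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{table}
For $d\geq2$, the conclusions of Theorem \ref{main} hold for every band projection in each of the ten symmetry classes.
\end{theorem}

\section{Hierarchical Rewriting Theory}\label{rewriting}

Fix a rapid $P$. The construction depends on a large integer $\ell_0$, chosen last. The constants $C,c,\mu$ depend neither on $\ell_0$ nor on $n$. With $\theta=\eta/5$, define for $\ell_0\leq\ell\leq n$
\[
\rho_\ell=2^{(1-\theta)\ell},\qquad s_\ell=2^{(1+\theta)\ell},\qquad\varepsilon_\ell=e^{-\ell^2},
\]
and put $\rho_{n+1}=\infty$. Since $(1-\theta)(1+\eta)\geq1+3\theta$, we have
\begin{equation}\label{tail}
\sum_{|z|>\rho_\ell}e^{|z|}\|F(z)\|\leq e^{-100s_\ell}.
\end{equation}
Consider the operators
\[
O^\ell_x(v)=\sum_{|y-x|\leq\rho_\ell}c_y(F(y-x)v).
\]
The untruncated operator $O_x:=O_x^{n+1}$ satisfies $\langle\psi|O_x(v)=0$.

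\head{The registers.}
\begin{itemize}
\item A \textit{block} of level $\ell$ is a dyadic cube $B$ of side $2^\ell$. It carries two \textit{registers} $a_B$ and $b_B$. The level of a register $g$ is denoted by $\ell(g)$.
\item Two registers are \textit{neighbors} if their levels differ by at most one and their blocks are within distance $10\cdot2^\ell$, where $\ell$ is the smaller level. This defines a graph of bounded degree, with graph distance $\dist$. The set $\mathcal N(g)$ consists of $g$ and its neighbors.
\item We color the registers with $q\leq C$ colors, so that distinct registers at graph distance at most $4$ have different colors.
\item We order the registers by level. Within a level the $a$'s precede the $b$'s, and registers of one type are ordered by color, with arbitrary ties.
\item $\Res(a_B)$ is the set of neighbors that come later than $a_B$. The set $\Res(b_B)$ consists of the $b$-registers of the children of $B$, and is empty at level $\ell_0$.
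\end{itemize}

A register of the block $B$ has the state space $\mathbb C|\emptyset\rangle\oplus\big((\mathbb C|\circ\rangle\oplus\mathcal V)\otimes\ell^2(B)\big)$, where $\mathcal V$ is odd. It is thus empty, or it holds a \textit{dummy} $(\circ,x)$ or a \textit{symbol} $(v,x)$. Put $f_g(v,x)=|\emptyset\rangle\langle v,x|$ and define the even operator
\[
\xi_g=e^{-s_\ell}\sum_x|\emptyset\rangle\langle\circ,x|+\sum_{x,i}L_g(v_i,x)f_g(v_i,x),\qquad
L_g(v,x)=\begin{cases}e^{s_\ell}O_x^\ell(v),&g=a_B,\\ e^{-10s_\ell}c_x(v),&g=b_B.\end{cases}
\]
The \textit{evaluation functional} is
\[
\ev_0=\langle\psi\otimes\emptyset|\prod_g(1+\xi_g),
\]
with earlier registers to the right.

\head{The rules.} On states in which $g$ is occupied and all registers of $\Res(g)$ are empty, let $R_g$ be the sum of the following even operations, where $\ell=\ell(g)$.
\begin{enumerate}
\item[(R0)] A dummy in $g$ is erased, with factor $e^{-s_\ell}$.
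\item[(R1)] If $g=a_B$ and $\ell<n$, its symbol moves to the $a$-register of the parent block, with factor $e^{s_\ell-s_{\ell+1}}$.
\item[(R2)] If $g=a_B$ and $\rho_\ell<|y-x|\leq\rho_{\ell+1}$, its symbol $(v,x)$ is replaced by $(F(y-x)v,y)$ in the $b$-register of level $\ell$ over $y$, with factor $-e^{11s_\ell}$.
\item[(R3)] If $g=b_B$, its symbol $(v,y)$ moves to the $b$-register of level $\ell-1$ over $y$, with factor $e^{10(s_{\ell-1}-s_\ell)}$. For $\ell=\ell_0$ the symbol part of $\xi_g$ is applied instead.
\item[(R4)] If $g=b_B$, then for each neighboring $a$-register $a$ of level $\ell$ we apply
\[
Z_a=-e^{-8s_\ell}\sum_{|y-x|\leq\rho_\ell}\sum_{i,j}\langle\bar v_i,F(y-x)v_j\rangle\,f_g(v_i,y)\,|\circ,x\rangle\langle v_j,x|_a .
\]
\end{enumerate}
Expand $F(z)$ in a real basis $(M_r)$ of the matrices commuting with $G$. Each term of $R_g$ is then a $G$-invariant elementary operation times a real coefficient. This coefficient depends only on $\ell$, the rule, $r$, and the offset $z=y-x$, and has modulus at most $e^{-s_\ell}$.

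\begin{proposition}\label{rules}
With the preceding notations, the following hold:
\begin{enumerate}
\item[\bf(i)] If $g$ is occupied and $\Res(g)$ is empty in the state $\chi$, then $\ev_0R_g\chi=\ev_0\chi$.
\item[\bf(ii)] If $a$ is the $a$-register of level $\ell_0$ over $x$ and $\mathcal N(a)$ is empty in $\chi$, then $\ev_0f_a(v,x)^*\chi=e^{s_{\ell_0}}\ev_0O_x^{\ell_0}(v)\chi$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof.} Terms of different $\xi_g$ commute when their field operators have disjoint supports. This gives \textbf{(ii)}. In \textbf{(i)} the case of a dummy is immediate.

For a symbol in $g=a_B$, substitute
\[
O_x^\ell(v)=O_x^{\ell+1}(v)-\sum_{\rho_\ell<|y-x|\leq\rho_{\ell+1}}c_y(F(y-x)v)
\]
in $\xi_g$ and move each term to the left, to the position of its target register. Every register passed is either in $\Res(g)$, hence empty, or has a disjoint support. Comparing weights gives (R1) and (R2). If $\ell=n$, all later registers are empty and the first term vanishes against $\langle\psi|$.

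For a symbol in $g=b_B$, move $\xi_g$ to the right. It commutes with the other $b$-registers of its level. Passing an $a$-register of its level produces $[\xi_g,\xi_a]=\xi_aZ_a$, which acts only on these two registers. This is (R4). The remaining term with address $y$ commutes with the $b$-registers of level $\ell-1$ other than the one over $y$, which is empty. This is (R3).$\qquad\blacksquare$

\section{Local Realization of the Rules}\label{local}

We now split each $R_g$ into local steps. We use a clock that travels through the circuit, as in [Kitaev, Shen, and Vyalyi 2002] and [Oliveira and Terhal 2008]. Machines on sparse lines at all scales occur in [Cubitt, P\'erez-Garc\'ia, and Wolf 2015]. Deadlock is prevented by acquiring locks in a fixed order, as in [Havender 1968].

\head{Locks.} Every register $g$ has a \textit{reservation} $r(g)$ and a \textit{data lock}. Locks are ranked as follows:
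\begin{itemize}
\item first the reservations of $a$-registers, by increasing level and then color;
\item next the reservations of $b$-registers, by decreasing level and then color;
\item last the data locks, by color.
\end{itemize}
The \textit{list} of $g$ consists of the reservations of $\Res(g)$ and the data locks of $\mathcal N(g)$, in increasing rank. These ranks are distinct and exceed the rank of $r(g)$.

\head{Cells.} A \textit{cell} is a graded space of bounded dimension, decomposed into $G$-invariant sectors, one of which is the one dimensional \textit{blank} sector. A \textit{configuration} specifies a sector for every cell. A register $g$ of level $\ell$ is built from a word and a track.

The \textit{word} consists of a cell $w_0=\mathbb C|\emptyset\rangle\oplus\mathbb C|\circ\rangle\oplus\mathcal V$ and of address cells $w_1,\dots,w_{d\ell}$, each blank or holding a bit. It is \textit{complete} if no cell is blank. It then encodes a dummy or a symbol.

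The \textit{track} is a rooted tree of bounded degree. A nonblank track cell is a \textit{trail}, a \textit{forward head}, or a \textit{backward head}. The track begins with an unbranched \textit{stem}. After the root, the stem contains one \textit{lock cell} for each entry of the list of $g$, in order, and it ends at the last of these. Stem cells carry no data, except that the lock cell of a reservation may be marked \textit{spent}. Beyond the stem a cell carries boundedly many bits, and a forward head also carries a \textit{hand}, which is a copy of $w_0$.

A register \textit{holds} a lock if its corresponding lock cell is nonblank and not spent. In addition, $g$ holds $r(g)$ whenever its root is nonblank. A configuration is \textit{legal} if it satisfies the following local conditions.
\begin{enumerate}
\item[(L1)] The parent of a nonblank track cell is a trail, and a trail has exactly one nonblank child.
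\item[(L2)] Each lock has at most one holder.
\item[(L3)] In the sequence (root, $w_0,\dots,w_{d\ell}$), the predecessor of a nonblank cell is nonblank.
\end{enumerate}
A legal nonblank register thus has exactly one head. It is \textit{running} if this head is backward or is beyond the stem. A configuration is \textit{valid} if it is legal, nothing is running, no cell is spent, and all nonblank registers have complete words.

\head{Steps.} There is one step for each position and direction of a head. A forward head moves to a child and leaves a trail. At a leaf it turns backward, provided its hand is empty. A backward head blanks its cell and moves to the parent, or disappears at the root. Spent marks persist until their cells are blanked.

Beyond the stem, a forward step may guess a bit, evaluate a Boolean gate on earlier bits, test a bit, or read the sector of a word cell in $\mathcal N(g)$ or of one of its own lock cells. Conditionally on a bit, it may also do one of the following:
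\begin{itemize}
\item change an address cell in $\mathcal N(g)$;
\item move its own $w_0$ into the empty hand, discard a dummy from the hand, or apply some $M_r$ to the hand;
\item contract the hand with a vector in the cell $w_0$ of a neighbor, leaving $\circ$ there;
\item \textit{hand over} to $g'\in\Res(g)$: mark its unspent lock cell for $r(g')$ as spent, put a forward head on the root of $g'$, and move the hand into the cell $w_0$ of $g'$;
\item if $g$ is a $b$-register of level $\ell_0$, remove $v$ from the hand and apply $c_y(v)$, where earlier bits specify $y$ in its block.
\end{itemize}
A failed test or an inapplicable operation gives zero. Every step carries a factor $\varepsilon_\ell$. The turn at a leaf carries a further real factor of modulus at most one, which may depend on the bits of the head.

Each step $S$ is multiplied on both sides by the projector enforcing those conditions (L1)--(L3) that involve a cell on which it acts. We have $S=Sp$, where $p$ is the projector stating that the head is in position, that these conditions hold, and that the lock to be entered, if any, is free. The steps are even and $G$-invariant, and $\|S\|\leq C\varepsilon_\ell$.

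\begin{lemma}\label{machine}
The tracks can be chosen and placed on the torus so that the following hold:
\begin{enumerate}
\item[\bf(i)] Each site carries at most $C$ cells. The steps and the conditions {\rm(L1)--(L3)} have range at most $C2^{\ell_0}$. A track of level $\ell$ has depth at most $2^\ell\ell^C$.
\item[\bf(ii)] Let $\chi$ be legal, with nothing running and with the head of $g$ at the end of its stem, at depth $\tau_g$. Apply the steps of $g$ until its track is blank. If $\chi$ is valid, the result is $\varepsilon_\ell^{-\tau_g}R_g\chi$, where a newly occupied register has its head at the root and the other tracks are unchanged. Otherwise the result has no valid component.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} \textit{The program.} The head reads the words of $\mathcal N(g)$ and tests that its own word is complete and that none of its cells is spent. It guesses the unique description of a term of $R_g$, tests that this term occurs, and computes the new address. It erases its word starting from the far end and performs the elementary operation. After a hand-over it writes the new address starting from $w_1$. These orders respect (L3). This part is a straight-line program with at most $\ell^C$ instructions. By inserting copies, we arrange that every bit is used boundedly often.

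It remains to look up the coefficient. Index the offsets by a cube of side $2^p$, where $2^p\leq C\rho_\ell$ for $\ell<n$ and $p=n$ for $\ell=n$. The track now branches along the tree of dyadic subcubes. At a subcube of side $2^h$, it copies from the parent the rule, the index $r$, and the $dh$ unused bits of the offset, and then selects a child. This takes at most $C(h+1)$ instructions. If the complete run through a leaf has $T$ steps, the factor at that leaf is the desired coefficient times $\varepsilon_\ell^{-T-\tau_g}$. Its modulus is at most one, since \textbf{(i)} gives $(T+\tau_g)\ell^2\leq s_\ell/10$.

This proves \textbf{(ii)} for valid $\chi$. A defect of validity at $g$ makes a test fail. A spent mark or an incomplete word in another register survives the run.

\textit{The layout.} Give a \textit{station} to each instruction, word cell, and lock, with a common station for the root, $w_0$, and $r(g)$. Between instructions the track visits the stations of the operands and carries their values in the head. It thus consists of \textit{legs} between stations, and each station ends boundedly many legs.

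Label the stations by pairs $(I_1\times\dots\times I_d,j)$, where the first entry is a dyadic subcube and $j$ numbers the stations attached to it. Stations outside the lookup tree are attached to the whole index cube. The number of pairs $(I,j)$ that occur at level $\ell$ is at most
\[
\nu_\ell:=\ell^C+C\sum_h(h+1)2^{p-h}\leq\ell^C+C2^p.
\]
For large $\ell_0$ we have $\sum_{\ell_0\leq\ell<n}\nu_\ell2^{-\ell}<1$. We can therefore choose successively $\nu_\ell$ residue classes modulo $2^\ell$ for each $\ell<n$, all disjoint as subsets of $\mathbb Z$. Assign these residues $t_\ell(I,j)\in[0,2^\ell)$ injectively, in the order of the left endpoints of the intervals $I$. For $\ell=n$, use any assignment in this order with bounded fibers. Place a station at the corner of its block plus $(t_\ell(I_i,j))_{i\leq d}$. Route each leg by changing one coordinate at a time, with one track cell per lattice point. A leg has length at most $C2^\ell$, which gives the depth bound.

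Suppose a leg passes through a given point. Since $d\geq2$, some coordinate of the point is a coordinate of one of the two end stations. This determines the level of that station, the side of its subcube, and its index $j$ up to boundedly many choices. Its register is then also determined up to boundedly many choices. A leg of the lookup tree joins equal cubes or a parent and a child. Each coordinate of the point therefore lies in the range of $t_\ell$ associated with the corresponding edge of the larger cube, and these ranges overlap boundedly for intervals of one length. Hence boundedly many stations, and boundedly many legs, are possible.$\qquad\blacksquare$

\head{The Hamiltonian.} We impose three kinds of constraints $D$:
\begin{enumerate}
\item[(H1)] the projector onto the violation of one instance of (L1)--(L3);
\item[(H2)] $D=p-S^*$, for each step $S$;
\item[(H3)] $D_{x,i}=p_x\big(O_x^{\ell_0}(v_i)-e^{-s_{\ell_0}}J_x(v_i)\big)^*$.
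\end{enumerate}
In (H3), $J_x(v)$ writes $(v,x)$ and a forward head at the root into the blank $a$-register of level $\ell_0$ over $x$. The projector $p_x$ requires all registers within graph distance $2$ of this one to be blank.

The $\Pi_i$ are the support projectors of $D^*D$ in (H1) and (H2), and of $\sum_iD_{x,i}^*D_{x,i}$ in (H3). They are even and $G$-invariant, Theorem \ref{main}\textbf{(i)} holds, and
\begin{equation}\label{compare}
\sum_DD^*D\leq CH.
\end{equation}

\head{The ground state.} Let $\Lambda_g$ enforce all conditions (L1)--(L3) involving a cell on which some step of $g$ acts. Let $S_g$ be the sum of the steps of $g$. On the range of $\Lambda_g$ these steps have orthogonal domains, and each head position is reached by boundedly many of them. Hence $\|S_g\Lambda_g\|\leq C\varepsilon_\ell$.

The \textit{completion} $C_g$ projects onto the states in the range of $\Lambda_g$ in which $g$ is running, and then applies $S_g$ until the track is blank. Among the registers, it acts only on those within graph distance $2$ of $g$. Summing a geometric series gives
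\begin{equation}\label{Cg}
\|C_g\|\leq C\varepsilon_{\ell(g)},\qquad C_g^2=0.
\end{equation}
On valid configurations put $\ev_1=\big(\prod_g\varepsilon_{\ell(g)}^{-t_g}\big)\ev_0$, where $t_g$ is the depth of the head of $g$ and the product is over nonblank registers. Put $\ev_1=0$ elsewhere. Define $\Psi$ by
\[
\langle\Psi|=\ev:=\ev_1\prod_g(1+C_g),
\]
with the product ordered by color. The blank component of $\Psi$ is $\psi$, so $\Psi\neq0$.

\begin{theorem}\label{kernel}
Every constraint satisfies $D\Psi=0$.
\end{theorem}

\noindent\textbf{Proof.} No step repairs a violated condition. Hence $\ev\chi=\ev S\chi=0$ for illegal $\chi$. On a legal state, $\ev$ completes all running registers and then applies $\ev_1$.

These completions commute on legal states. Indeed, two heads beyond their stems hold disjoint sets of data locks, so they operate on different words and different physical blocks. A hand-over affects only a blank track. A backward step changes only its own track. The last backward step also requires its own $w_0$ to be blank, but no other register can change whether $w_0$ is blank while the root is nonblank. In the same way, an enabled step from the stem of $g$, and the subsequent completion of $g$, commute with the other completions. Here we use that a completion never makes a free lock held.

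Let $\chi=p\chi$ be legal, where $S=Sp$ is a step of $g$. We must show that $\ev S\chi=\ev\chi$. By the preceding paragraph we may assume that no other register is running. If $g$ is running, the equality is the definition of $C_g$. If the head advances inside the stem, the factor $\varepsilon_\ell$ cancels the change of $\varepsilon_\ell^{-t_g}$. If the head leaves the stem, we use Lemma \ref{machine}\textbf{(ii)}. For invalid $\chi$ both sides vanish. For valid $\chi$, the register $g$ holds the reservations of $\Res(g)$, so these registers are blank and Proposition \ref{rules}\textbf{(i)} applies.

Finally, on the range of $p_x$ the operator $J_x$ preserves both legality and illegality. There $J_x$ and $O_x^{\ell_0}$ commute with the completions of the running registers. Thus (H3) follows from Proposition \ref{rules}\textbf{(ii)}.$\qquad\blacksquare$

\section{The Dressing Transformation}\label{dressing}

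\head{The mirror system.} As in [Hastings 2019], we adjoin for the purposes of the proof a second copy of the fermions, in the vacuum $\bar\psi$ of $1-P$. Antiunitary elements of $G$ act on this copy with an extra sign. With $h=2P-1$, the involutions $h\otimes\sigma_3$ and $1\otimes\sigma_2$ anticommute, are $G$-invariant, and are odd under conjugation. The operator
\[
\mathcal R=\exp\Big(\frac\pi4\,h\otimes\sigma_3\sigma_2\Big)=\frac{1+h\otimes\sigma_3\sigma_2}{\sqrt2}
\]
conjugates the second into the first. Hence $\psi\otimes\bar\psi$ is a product state for the exponentially localized fields $d_x(v)=c(\mathcal R\delta_xv)$.

\head{Norms.} A \textit{vertex} is either a register or a block of level $\ell_0$, the latter equipped with its $d$-fields and joined to its two registers. The resulting graph has degree at most $\Delta\leq C$. The state $\Omega=\psi\otimes\bar\psi\otimes\text{blank}$ is a product of vertex states $\Omega_j$. For a connected set $Y$ of vertices put $m(Y)=\sum_{j\in Y}\ell(j)^{3/2}$. For a sum $Z=\sum_YZ_Y$ of even terms, and for an operator $A=\sum_{Y\ni j}A_Y$ attached to a vertex $j$, define
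\[
\|Z\|_\kappa=\sup_j\sum_{Y\ni j}e^{\kappa m(Y)}\|Z_Y\|,\qquad|A|_\kappa=\sum_{Y\ni j}e^{\kappa m(Y)}\|A_Y\| .
\]
The decompositions are part of the data. Put $\delta=e^{-\ell_0^2/2}$.

\begin{lemma}\label{exponential}
For any fixed $\kappa$ and large $\ell_0$, we have $\Psi\otimes\bar\psi=e^{X_q}\cdots e^{X_1}e^{X_0}\Omega$, where the $X_i$ have $G$-invariant terms and $\|X_i\|_\kappa\leq\delta$.
\end{lemma}

\noindent\textbf{Proof.} For $i\geq1$, let $X_i$ be the sum of the $C_g^*$ of one color. These commute and have square zero. By \eqref{Cg}, a register of level $\ell$ contributes at most $\exp(C\kappa\ell^{3/2}-\ell^2)$ to the norm. At level $\ell_0$ we use here that $C_g$ is at most linear in the $c$-fields, which we expand in $d$-fields.

Consider next the vector dual to $\ev_1$. In $\xi_g^*$, let each creation operator also create a head at depth $t\leq\tau_g$ and its trail, summed over $t$ with weights $\varepsilon_\ell^{-t}$. This multiplies norms by at most $e^{s_\ell/5}$. Write the result as $\zeta_g^\circ+\zeta_g^++\zeta_g^-$. The first term creates a dummy. The other two contain the creation and annihilation parts of the field operator relative to $\psi$.

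Two creation operators on one register multiply to zero. Moreover $[\zeta_g^-,\zeta_{g'}^+]$ only creates register states, so it commutes with all the $\zeta$'s. Normal ordering therefore shows that the vector dual to $\ev_1$ is $\Lambda e^X\Omega$, where $\Lambda$ enforces (L2) and
\[
X=\sum_g(\zeta_g^\circ+\zeta_g^+)+\sum_{g<g'}[\zeta_g^-,\zeta_{g'}^+].
\]
Creation cannot repair (L2). Hence $\Lambda e^X\Omega=e^{X_0}\Omega$, where $X_0$ is obtained by multiplying each term of $X$ on the left by the instances of (L2) that it can affect.

We have $\|\zeta_g^\circ\|\leq e^{-s_\ell/2}$. The parts of $\zeta_g^-$ and $\zeta_g^+$ on a block of level $\ell_0$ at distance $r$ from the block of $g$ have norms at most
\[
e^{2s_\ell-\mu r}\qquad\text{and}\qquad e^{-9s_\ell-\mu r}.
\]
For an $a$-register the second bound follows from \eqref{tail}, because $O_x(v)^*$ has no creation part. In a commutator, $\zeta^+$ belongs to the later register. Thus every term of $X_0$ has norm at most $e^{-s_\ell/2-\mu r/2}$, where $\ell$ is the highest level involved and $r$ is the distance between the blocks involved.

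Connect the support of such a term by descending to level $\ell_0$ and following a shortest path there. This gives $m(Y)\leq C\ell^{5/2}+C\ell_0^{3/2}2^{-\ell_0}r$. For given $\ell$ and $r$, the number of these sets through a vertex is polynomial in $2^\ell+r$. Summation gives $\|X_0\|_\kappa\leq\delta$.$\qquad\blacksquare$

\begin{theorem}\label{unitary}
Given $C_1$, put $\kappa=2+3C_1$. For large $\ell_0$ there is a unitary $U$ such that the following hold:
\begin{enumerate}
\item[\bf(i)] $U\Omega$ is proportional to $\Psi\otimes\bar\psi$.
\item[\bf(ii)] $U=U_{q+1}$, where $U_0=1$, $\dot U_t=U_tK_t$, the terms of $K_t$ are $G$-invariant, and $\|K_t\|_\kappa\leq C\delta$.
\item[\bf(iii)] If $A$ involves only vertices of level at least $\ell/2$ and $|A|_3\leq e^{C_1\ell^{3/2}}$, then $|U^*AU-A|_1\leq C\delta$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof.} For $Z=\sum Z_Y$ put $u_Y=(Z_Y-\langle Z_Y\rangle_\Omega)\Omega_Y$ and
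\[
K(Z)_Y=|u_Y\rangle\langle\Omega_Y|-|\Omega_Y\rangle\langle u_Y|.
\]
The map $K$ is real linear, $\|K(Z)\|_\lambda\leq\|Z\|_\lambda$, and $K(Z)\Omega=(Z-\langle Z\rangle_\Omega)\Omega$. Assign a commutator of two terms to the union of their supports. Since $\#Y\leq m(Y)$, we have for $0\leq\lambda'<\lambda$
\begin{equation}\label{bracket}
\|[Z,K]\|_{\lambda'}\leq\frac{4\|Z\|_\lambda\|K\|_\lambda}{\lambda-\lambda'},\qquad
|[A,K]|_{\lambda'}\leq\frac{2|A|_\lambda\|K\|_\lambda}{\lambda-\lambda'}.
\end{equation}
Starting from $Z_j(0)=X_j$, solve for $t\in[i,i+1]$ the system
\[
\dot Z_j=[Z_j,K_t],\qquad K_t=K(Z_i(t)),\qquad j=0,\dots,q.
\]
We use the abstract Cauchy--Kovalevskaya theorem of [Nishida 1977] in the following form. A quadratic equation on a scale of Banach spaces with the bound \eqref{bracket} and sufficiently small data has a solution for unit time, whose norm at $\lambda-1$ is at most twice the norm of the data at $\lambda$. Applying it $q+1$ times, with Lemma \ref{exponential} at $\kappa+q+1$, gives \textbf{(ii)}.

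Since $Z_j(t)=U_t^*X_jU_t$, on $[i,i+1]$ we have $\frac d{dt}U_t\Omega=(X_i-\langle Z_i\rangle_\Omega)U_t\Omega$. This proves \textbf{(i)}.

In \textbf{(iii)}, every term of $K_t$ that meets $A$ has $m(Y)\geq\ell^{3/2}/3$. Therefore
\[
|[A,K_t]|_2\leq2|A|_3\,e^{-(\kappa-2)\ell^{3/2}/3}\|K_t\|_\kappa\leq C\delta.
\]
The difference $B_t=U_t^*AU_t-A$ solves $\dot B_t=[B_t,K_t]+[A,K_t]$. Apply \eqref{bracket} to the $k$th term of its Dyson series, with $k$ equal decrements from $2$ to $1$. This gives $|B_t|_1\leq C\delta\sum_{k\geq0}(C\delta k)^k/k!\leq C\delta$.$\qquad\blacksquare$

\head{Proof of Theorem \ref{main}(iv).} The Euclidean diameter of $Y$ is at most $C\sum_{j\in Y}2^{\ell(j)}$, so $e^{m(Y)}$ dominates each of its powers. Thus $K_t$ satisfies \eqref{LGA} in the $d$-fields. The change of fields $\mathcal R$ also has a generator satisfying \eqref{LGA}. Hence $\Psi\otimes\bar\psi$ and $\bar\psi\otimes\psi$ are both in the phase of a product state. It follows that $\Psi$, $\Psi\otimes\bar\psi\otimes\psi$, and $\psi$ are in the same phase.$\qquad\blacksquare$

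\section{The Spectral Gap Theorem}\label{gap}

After dressing, we bound the errors relative to the excitations of $\Omega$, as in [Bravyi, Hastings, and Michalakis 2010] and [De Roeck and Salmhofer 2019]. The new difficulty is that arbitrarily many heads may wait for a single one, so the energy does not control the number of excitations. We count excitations with weights that depend on the configuration.

\head{Waiting chains.} Let $Q_g=1-\Lambda_g+\Lambda_g\sum p$, where the sum is over the steps of $g$. This is a projector, and we call $g$ \textit{active} when it equals one. Let $\mathcal S$ be the set of nonblank registers of a configuration, which need not be legal.

If $g\in\mathcal S$ is not active, its head waits at a lock with a unique holder $g'\in\mathcal S$. Both the activity of $g$ and the choice of $g'$ are determined within graph distance $2$ of $g$. If $g'$ is not active either, it waits at a lock of strictly greater rank. This is so because lists are increasing and the list of $g'$ lies above $r(g')$.

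Following holders thus gives a chain $g=g_0,g_1,\dots,g_m=:e(g)$ which ends at an active register. The ranking of the locks has two consequences.
\begin{enumerate}
\item[(C1)] A chain has at most $C$ members on each level.
\item[(C2)] If $g_i$ waits for the reservation of an $a$-register, then $i\leq C\ell(g_i)$. If it waits for any other lock, then $m-i\leq C\ell(g_i)$.
\end{enumerate}
Put $\vartheta=\min(2^{-d-1},1/(2\Delta))$. For every vertex $j$ define
\[
h_j=\max\Big(0,\ \max_{g\in\mathcal S}\big(2\ell(g)-2\ell(j)-\dist(j,g)\big)\Big),\qquad
W_j=\vartheta^{h_j}+\sum_{g\in\mathcal S}\vartheta^{h_g+\dist(j,e(g))}.
\]

\begin{lemma}\label{weights}
The weights have the following properties:
\begin{enumerate}
\item[\bf(i)] $W_j\leq C$. Moreover $W_j\geq1$ if $\mathcal S=\emptyset$ or if $j$ has maximal level in $\mathcal S$.
\item[\bf(ii)] $\sum_{g\in\mathcal S}W_g\leq C\sum_{g\ \mathrm{active}}W_g$.
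\item[\bf(iii)] Let $Y$ be connected, let $j,k\in Y$, and put $L=\sum_{i\in Y}\ell(i)$. If the configurations $\sigma,\sigma'$ agree outside $Y$, then $W_j(\sigma)\leq e^{CL}W_k(\sigma')$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} We use throughout that $\sum_k\vartheta^{\dist(j,k)}\leq2$.

\textbf{(i)} Fix $e$, and let $g^*$ have the maximal level $\ell^*$ among the registers with $e(g)=e$. By (C1), all of these lie within Euclidean distance $C2^{\ell^*}$ of $e$. At most $C2^{d(\ell^*-\ell)}$ of them have level $\ell$. Each of those satisfies $\dist(g,g^*)\leq\ell^*-\ell+C$, so $h_g\geq\ell^*-\ell-C$. Hence $\sum_{e(g)=e}\vartheta^{h_g}\leq C$, and $W_j\leq C$ follows. In the two stated cases $h_j=0$.

\textbf{(ii)} The left side is at most $3\sum_{g\in\mathcal S}\vartheta^{h_g}$, and $\vartheta^{h_g}$ is a term of $W_{e(g)}$.

\textbf{(iii)} The function $h_j$ is $3$-Lipschitz in $j$. The contribution of $g$ to its maximum is at most $\ell(g)$, so $|h_i(\sigma)-h_i(\sigma')|\leq L$ for every $i$. This handles the first term of $W_j$.

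Consider the term of some $g\in\mathcal S(\sigma)$. If its chain stays at distance greater than $2$ from $Y$, it is also a chain of $\sigma'$. The term is then at most $e^{CL}$ times the corresponding term of $W_k(\sigma')$.

Otherwise let $g_i$ be the first member within distance $2$ of $Y$. Suppose that $i=0$, or that $g_{i-1}$ waits for the reservation of an $a$-register. Then $\dist(g,k)\leq CL$ by (C2). There are at most $e^{CL}$ such $g$, and each has $\vartheta^{h_g(\sigma)}\leq e^{CL}\vartheta^{h_k(\sigma')}$.

In the remaining case, $g_0,\dots,g_{i-1}$ wait at the same locks in both configurations. By (C2), both chains end within distance $CL$ of $j$ and $k$. The corresponding terms are again comparable.$\qquad\blacksquare$

\begin{theorem}\label{gapthm}
For large $\ell_0$, every $\Phi'\perp\Psi$ satisfies $\|\Phi'\|^2\leq e^{C\ell_0}\langle\Phi',H\Phi'\rangle$.
\end{theorem}

\noindent\textbf{Proof.} \textit{Grouping the constraints.} We use the following operators $\mathcal D$, each attached to a vertex and each with a leading part $\mathcal D^0$.
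\begin{itemize}
\item For a register, $\mathcal D=1-\Lambda_g+\sum\Lambda_g(p-S^*)$ and $\mathcal D^0=Q_g$. The summands of $\mathcal D$ have orthogonal ranges.
\item For $x$ in a block of level $\ell_0$, $\mathcal D=D_{x,i}$ and $\mathcal D^0=p_xO_x(v_i)^*$.
\item For such $x$ we also take the mirror annihilators $\mathcal D=\mathcal D^0=c_{\rm mirror}((1-P)\delta_xv_i)^*$.
\end{itemize}
All $\mathcal D$ annihilate $\Psi\otimes\bar\psi$, and all $\mathcal D^0$ annihilate $\Omega$. Put $\Phi=U^*(\Phi'\otimes\bar\psi)$. By \eqref{compare},
\begin{equation}\label{energy}
\sum_{\mathcal D}\|U^*\mathcal DU\Phi\|^2\leq C\langle\Phi',H\Phi'\rangle .
\end{equation}
At level $\ell$ we have $|\mathcal D|_3\leq e^{C_1\ell^{3/2}}$, with $C_1$ independent of $\ell_0$. This fixes $C_1$ in Theorem \ref{unitary}. The bound on $S_g\Lambda_g$ and \eqref{tail} give $|\mathcal D-\mathcal D^0|_1\leq\delta$. Hence
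\[
U^*\mathcal DU=\mathcal D^0+E,\qquad|E|_1\leq C\delta,\qquad E\Omega=0.
\]
Let $n_j=1-|\Omega_j\rangle\langle\Omega_j|$. Regard $W_j$ as a diagonal operator, and put
\[
\nu_j=\langle\Phi,W_jn_j\Phi\rangle,\qquad\nu=\sum_j\nu_j.
\]
Since $\Phi\perp\Omega$, Lemma \ref{weights}\textbf{(i)} gives $\nu\geq\|\Phi\|^2$. Below, $W$ denotes the weight of the vertex to which $\mathcal D$ is attached.

\textit{The leading parts.} We claim that
\begin{equation}\label{leading}
\nu\leq e^{C\ell_0}\sum_{\mathcal D}\|W^{1/2}\mathcal D^0\Phi\|^2 .
\end{equation}
For the registers this is Lemma \ref{weights}\textbf{(ii)}. For a block $j$, the operator $n_j$ is at most the number operator of its $d$-modes. Since $P=F/N$, each $d$-annihilator is a combination of the $O_x(v_i)^*$ and the mirror annihilators, with exponentially decaying coefficients. The weights commute with the fields. By Lemma \ref{weights}\textbf{(iii)}, the weights of two blocks at distance $r$ have ratio at most $\exp(C\ell_0(1+2^{-\ell_0}r))$. For large $\ell_0$, the Cauchy--Schwarz inequality therefore bounds the contribution of the blocks to $\nu$ by
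\[
e^{C\ell_0}\Big(\sum_{x,i}\|W^{1/2}O_x(v_i)^*\Phi\|^2+\text{mirror terms}\Big).
\]
Inserting $p_x$ costs at most $C\langle\Phi,W(1-p_x)\Phi\rangle$ per term. This is at most $e^{C\ell_0}$ times the sum of $\nu_g$ over the nearby registers, which has already been bounded. This proves \eqref{leading}.

\textit{The errors.} Write a vector as $u=\sum_Zu_Z\otimes\Omega_{Z^c}$, where exactly the vertices of $Z$ are excited in $u_Z$. Put $\widehat u=\sum_Z|u_Z\rangle\langle\Omega_Z|$, each term acting on $Z$. The map $u\mapsto\widehat u$ is linear and $E\Omega=0$, so
\[
E=\sum_YE'_Y,\qquad E'_Y=E_Y-\widehat{E_Y\Omega}.
\]
The operator $E'_Y$ acts on $Y$, annihilates $\Omega_Y$, and has norm at most $2^{\#Y+1}\|E_Y\|$. Let $j$ be the vertex to which $E$ is attached. Fixing the configuration outside $Y$ and using Lemma \ref{weights}\textbf{(iii)}, we obtain
\[
\|W_j^{1/2}E'_Y\Phi\|^2\leq e^{CL}\|E'_Y\|^2\sum_{k\in Y}\nu_k\leq e^{2m(Y)}\|E_Y\|^2\sum_k\vartheta^{\dist(j,k)}\nu_k .
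\]
The last inequality holds for large $\ell_0$, because $\#Y\leq L\leq\ell_0^{-1/2}m(Y)$. We sum the square roots over $Y$, and then sum over the at most $C2^{d\ell_0}$ operators attached to each vertex. This gives
\begin{equation}\label{errors}
\sum_{\mathcal D}\|W^{1/2}E\Phi\|^2\leq e^{C\ell_0}\delta^2\nu .
\end{equation}

Combining \eqref{energy}, \eqref{leading}, \eqref{errors}, and $W\leq C$ yields
\[
\nu\leq e^{C\ell_0}\langle\Phi',H\Phi'\rangle+e^{C\ell_0-\ell_0^2}\,\nu .
\]
We now fix $\ell_0$ so large that all earlier requirements hold and the last coefficient is at most $1/2$.$\qquad\blacksquare$

\medskip
Theorems \ref{kernel} and \ref{gapthm} give parts \textbf{(ii)} and \textbf{(iii)} of Theorem \ref{main}, whose proof is now complete.

\section{Applications}\label{applications}

\subsection{Rapid Dirac Models}

Let $\Gamma_0,\dots,\Gamma_d$ be anticommuting Hermitian involutions on $\mathcal V$. Assume that $\sum m_i(k)\Gamma_i$ commutes with $G$ and is odd under conjugation whenever the real function $m_0$ is even and the real functions $m_1,\dots,m_d$ are odd. The \textit{lattice Dirac model} is the band projection
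\begin{equation}\label{Dirac}
P=\frac12\Big(1+\sum_{i=0}^d\frac{m_i}{\|m\|}\Gamma_i\Big),\qquad m_0=d-1-\sum_{i=1}^d\cos k_i,\quad m_i=\sin k_i,
\end{equation}
where $\|\cdot\|$ is the Euclidean norm. The square root in $\|m\|$ has branch points, which we must remove. For Chern bands in two dimensions, Gaussian generators are familiar from [Kapit and Mueller 2010]. The link between super-exponential decay and entire symbols is discussed in [Bezrukavnikov and Kapustin 2019]. The following construction works for all dimensions and symmetries.

\begin{proposition}\label{rapid}
The model \eqref{Dirac} is homotopic through band projections to a rapid one.
\end{proposition}

\noindent\textbf{Proof.} For $\lambda\in2\pi\mathbb Z^d$ put $q_\lambda(k)=\sum_i(k_i-\lambda_i)^2$, and define the periodic functions
\[
A=\prod_\lambda\big(1-e^{-q_\lambda}\big),\qquad u=\sum_\lambda e^{-q_\lambda}\,\frac{k-\lambda}{q_\lambda},\qquad B=A\sum_{i=1}^du_i^2 .
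\]
The diagonal terms of $\sum u_i^2$ are $e^{-2q_\lambda}/q_\lambda$. Thus each $q_\lambda$ occurs at most once in any denominator, and $A$, $Au$, and $B$ are entire. For $k=x+iy$, both $|1-e^{-q_\lambda}|$ and $|(1-e^{-q_\lambda})/q_\lambda|$ are at most $1+e^{\|y\|^2-\|x-\lambda\|^2}$. Hence these three functions are bounded by $\exp(C(1+\|y\|)^{d+2})$. Shifting contours shows that their Fourier coefficients are at most $C\exp(-c|z|^{1+1/(d+1)})$.

On the real torus, $A$ and $B$ are even and nonnegative, and $u$ is odd. The function $A$ vanishes only at $k=0$, where $B=\prod_{\lambda\neq0}(1-e^{-\|\lambda\|^2})>0$. Thus $N=A+B$ is positive, and
\[
m'=\frac{(A-B,\ 2Au)}{A+B}
\]
is a unit vector. Replacing $m$ by $m'$ in \eqref{Dirac} gives a rapid band projection.

Both $m'$ and $m/\|m\|$ take the value $(-1,0,\dots,0)$ only at $k=0$. Stereographic projection from this point sends $m'$ to $u$, and sends $m/\|m\|$ to an odd function $u^0$. Near $k=0$, each of $u$ and $u^0$ is a positive multiple of $k/\|k\|^2$ plus a bounded term. Hence $(1-t)u^0+tu$ defines a continuous homotopy of maps to $S^d$ with the required parities. It can be smoothed while keeping these parities.$\qquad\blacksquare$

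\subsection{The Periodic Table}

We use the classification in the following form; see [Kitaev 2009], [Ryu et al.\ 2010], and [Freed and Moore 2013]. In each of the ten classes, every band projection becomes homotopic, after adding constant band projections, to a direct sum of constant projections and of models \eqref{Dirac} in subsets of the variables $k_1,\dots,k_d$.

\head{Proof of Theorem \ref{table}.} Apply Proposition \ref{rapid} to each summand, in its own variables. A direct sum of rapid projections is rapid, as one sees by multiplying their functions $N$. A smooth homotopy $P_t$ is implemented by the quadratic generator associated with $[\dot P_t,P_t]$, which satisfies \eqref{LGA}. Thus the vacuum of $P$ is in the phase of the vacuum of a rapid projection, to which Theorem \ref{main} applies.$\qquad\blacksquare$

\medskip
The theorem covers, for example, the $p+ip$ superconductor, the three dimensional topological insulator, the lattice version of ${}^3$He-B, and the four dimensional quantum Hall state. In each case every projector has the full protecting on-site symmetry.

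\subsection{Infinite Systems and Chiral Phases}

\begin{corollary}
For $P$ as in Theorem \ref{table}, there are a sum $H$ of $G$-invariant projectors of bounded range on $\mathbb Z^d$, with sites of bounded dimension, and a pure state $\omega$ in the phase of $P$, such that $\omega(\Pi_i)=0$ for all $i$ and
\[
\omega(A^*[H,A])\geq\gamma\big(\omega(A^*A)-|\omega(A)|^2\big)\quad\text{for all local }A.
\]
\end{corollary}

\noindent\textbf{Proof.} Pass to a subsequence of tori along which the site spaces stabilize locally and the projectors and ground states converge locally. The two displayed properties pass to the limit. The generators relating $\Psi$ to the free vacuum satisfy \eqref{LGA} uniformly and are piecewise equicontinuous in time. Along a further subsequence they converge locally, and the Lieb--Robinson bound gives convergence of the automorphisms. Hence $\omega$ is in the phase of $P$ and, in particular, is pure.$\qquad\blacksquare$

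\medskip
By [Kapustin and Sopenko 2020], the Hall conductance of a gapped ground state depends only on the state and is invariant under such charge conserving evolutions. For a Chern insulator, $\omega$ therefore has the nonzero Hall conductance of $P$. The conjectures on chiral phases recalled in the introduction thus cannot hold without further hypotheses.

\head{Remark on the scope of the result.} Our Hamiltonians are not translation invariant, and their projectors depend on position through arbitrarily small amplitudes. We do not decide whether translation invariant examples exist. The uniqueness and the gap are proved on dyadic tori and in the GNS representation of $\omega$. We make no claim about open boundary conditions or about other ground states on $\mathbb Z^d$. The proof uses that the annihilators of $\psi$ are linear in the fields, so it does not address phases without a free fermion representative.

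\section*{References}

{\small\parindent=0pt\parskip=2pt

Bachmann, S., Z. Du, and M. Fraas [2026], Free Fermion frustration-free models have zero Hall conductance, arXiv:2610.21172.

Bezrukavnikov, R. and A. Kapustin [2019], Localization properties of Chern insulators, arXiv:1808.07602.

Bravyi, S., M. B. Hastings, and S. Michalakis [2010], Topological quantum order: stability under local perturbations, \textit{J. Math. Phys.} \textbf{51}, 093512.

Chen, L., T. Mazaheri, A. Seidel, and X. Tang [2014], The impossibility of exactly flat non-trivial Chern bands in strictly local periodic tight binding models, arXiv:1311.4956.

Cubitt, T. S., D. P\'erez-Garc\'ia, and M. M. Wolf [2015], Undecidability of the spectral gap, \textit{Nature} \textbf{528}, 207.

DeMarco, M. and X.-G. Wen [2021], A commuting projector model with a non-zero quantized Hall conductance, arXiv:2102.13057.

De Roeck, W. and M. Salmhofer [2019], Persistence of exponential decay and spectral gaps for interacting fermions, \textit{Commun. Math. Phys.} \textbf{365}, 773.

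Dubail, J. and N. Read [2015], Tensor network trial states for chiral topological phases in two dimensions and a no-go theorem in any dimension, \textit{Phys. Rev. B} \textbf{92}, 205307.

Freed, D. S. and G. W. Moore [2013], Twisted equivariant matter, \textit{Ann. Henri Poincar\'e} \textbf{14}, 1927.

Hastings, M. B. [2006], Solving gapped Hamiltonians locally, \textit{Phys. Rev. B} \textbf{73}, 085115.

Hastings, M. B. [2019], The stability of free Fermi Hamiltonians, \textit{J. Math. Phys.} \textbf{60}, 042201.

Havender, J. W. [1968], Avoiding deadlock in multitasking systems, \textit{IBM Systems J.} \textbf{7}, 74.

Jones, C., N. Sopenko, and R. Thorngren [2026], Quantum cellular automata and invertible phases of matter, arXiv:2608.26456.

Kapit, E. and E. Mueller [2010], Exact parent Hamiltonian for the quantum Hall states in a lattice, \textit{Phys. Rev. Lett.} \textbf{105}, 215303.

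Kapustin, A. and L. Fidkowski [2020], Local commuting projector Hamiltonians and the quantum Hall effect, arXiv:1810.07756.

Kapustin, A. and N. Sopenko [2020], Hall conductance and the statistics of flux insertions in gapped interacting lattice systems, arXiv:2006.14151.

Kennedy, R. and M. R. Zirnbauer [2016], Bott periodicity for $\mathbb Z_2$ symmetric ground states of gapped free-fermion systems, \textit{Commun. Math. Phys.} \textbf{342}, 909.

Kitaev, A. [2006], Anyons in an exactly solved model and beyond, \textit{Ann. Phys.} \textbf{321}, 2.

Kitaev, A. [2009], Periodic table for topological insulators and superconductors, \textit{AIP Conf. Proc.} \textbf{1134}, 22.

Kitaev, A., A. Shen, and M. Vyalyi [2002], \textit{Classical and Quantum Computation}, American Mathematical Society.

Lemm, M. and E. Mozgunov [2019], Spectral gaps of frustration-free spin systems with boundary, arXiv:1801.08915.

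Levin, M. A. and X.-G. Wen [2005], String-net condensation: a physical mechanism for topological phases, \textit{Phys. Rev. B} \textbf{71}, 045110.

Metlitski, M. A. [2019], A 1d lattice model for the boundary of the quantum spin-Hall insulator, arXiv:1908.08958.

Nishida, T. [1977], A note on a theorem of Nirenberg, \textit{J. Differential Geom.} \textbf{12}, 629.

Oliveira, R. and B. M. Terhal [2008], The complexity of quantum spin systems on a two-dimensional square lattice, \textit{Quantum Inf. Comput.} \textbf{8}, 900.

Read, N. [2017], Compactly supported Wannier functions and algebraic $K$-theory, \textit{Phys. Rev. B} \textbf{95}, 115309.

Ryu, S., A. P. Schnyder, A. Furusaki, and A. W. W. Ludwig [2010], Topological insulators and superconductors: tenfold way and dimensional hierarchy, \textit{New J. Phys.} \textbf{12}, 065010.

Sengoku, S., H. C. Po, and H. Watanabe [2025], Quasi-local frustration-free free fermions, arXiv:2505.01010.

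Son, J. H. and J. Alicea [2019], Commuting-projector Hamiltonians for two-dimensional topological insulators: edge physics and many-body invariants, \textit{Phys. Rev. B} \textbf{100}, 155107.

Wang, Z., S.-Q. Ning, and X. Chen [2018], Exactly solvable model for two-dimensional topological superconductors, \textit{Phys. Rev. B} \textbf{98}, 094502.

}

\end{document}
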